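\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,tikz}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\bool}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PATH}{\mathsf{PATH}}
\newcommand{\PAR}{\mathsf{PAR}}
\newcommand{\MV}{\mathsf{MV}}
\newcommand{\LOOK}{\mathsf{LOOK}}
\newcommand{\Nec}{Ne\v{c}iporuk}
\newcommand{\head}[1]{\vspace{0.2cm}\noindent\textbf{#1}}

\begin{document}

\title{Determinant Lower Bounds and Separations for\\ Branching Programs from Shrinkage}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Branching programs model both linear-algebraic computation and space-bounded nondeterminism. For programs that may read their variables any number of times, the main lower bound technique is \Nec's count of subfunctions. It gives only the trivial bound $\Omega(N^2)$ for algebraic programs computing the $N\times N$ determinant, and it cannot tell a function from its complement.

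In this paper, we adapt the approach of Cavalar and Lu to comparator circuits, which shrinks only the part of a device that touches the input and controls the rest by a structural lemma. With a new structural lemma for branching programs, we obtain the following.
\begin{itemize}
\item \textbf{Determinant Lower Bounds.} Over every field, an algebraic branching program for the $N\times N$ determinant has $\Omega(N^{5/2})$ edges labelled by variables. This holds even if the program is only correct on $0/1$ matrices. To our knowledge, no bound of the form $N^{2+\varepsilon}$ was known.
\item \textbf{Separations.} For any two of the nondeterministic, co-nondeterministic and parity modes of acyclic branching programs, some explicit function of $n$ bits has size $O(n)$ in the first mode and needs size $\Omega(n^{5/4})$ in the second. The same gap separates span programs from parity branching programs.
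\item \textbf{Parity Branching Programs.} An explicit function has parity branching program size $\Theta(n^{3/2}/\sqrt{\log n})$. This exceeds the previous record of $\Omega(n^{3/2}/\log n)$, which is the limit of \Nec's method.
\end{itemize}
\end{abstract}

\newpage
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A \emph{branching program} over a field $\F$ is a directed acyclic graph with a source and a target. Every edge is labelled by an element of $\F$ or by a literal, that is, $x_i$ or $1-x_i$. The \emph{value} of the program is the sum, over all paths from the source to the target, of the product of the labels on the path (see Figure~\ref{fig:det}). An edge labelled by a literal is a \emph{contact}, and the \emph{size} of the program is its number of contacts. Constant edges are free, which only makes lower bounds stronger.

\begin{figure}[h]
\centering
\begin{tikzpicture}[v/.style={circle,fill,inner sep=1.6pt},>=stealth]
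\node[v,label=left:{source}] (s) at (0,0) {};
\node[v,label=right:{target}] (t) at (6,0) {};
\node[v] (p) at (3,0.8) {};
\node[v] (q) at (2,-0.8) {};
\node[v] (r) at (4,-0.8) {};
\draw[->] (s) -- node[above] {$x_{11}$} (p);
\draw[->] (p) -- node[above] {$x_{22}$} (t);
\draw[->] (s) -- node[below] {$x_{12}$} (q);
\draw[->] (q) -- node[below] {$-1$} (r);
\draw[->] (r) -- node[below] {$x_{21}$} (t);
\end{tikzpicture}
\caption{A program of size 4 whose value is the $2\times2$ determinant.}
\label{fig:det}
\end{figure}

This definition covers several standard models. If the value is read as a polynomial, we get \emph{algebraic} branching programs, which simulate formulas and skew circuits with linear overhead. Over $\F_2$ we get \emph{parity} branching programs. If we ask whether some path has all its literals true, we get \emph{nondeterministic} branching programs. At polynomial size, the last two models capture $\oplus\mathsf{L}/\mathrm{poly}$ and $\mathsf{NL}/\mathrm{poly}$.

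The determinant is the central polynomial with small algebraic branching programs. Mahajan and Vinay~\cite{MV97} compute the $N\times N$ determinant with $O(N^4)$ edges. Formulas for it need size $\Omega(N^3)$, in both the Boolean~\cite{Klo66} and the algebraic~\cite{Kal85} setting. Those proofs use \Nec's method~\cite{Nec66}, and for algebraic or parity branching programs they give only $\Omega(N^2)$, the number of variables. The quadratic lower bounds of Chatterjee, Kumar, She and Volk~\cite{CKSV22} do not help either. They need a polynomial whose singular locus has large codimension, and for the determinant this codimension is 4.

A second basic question is how the modes of acceptance compare. Nondeterministic programs can be complemented~\cite{Imm88,Sze88} and can be simulated by parity programs~\cite{Wig94}. Span programs over $\F_2$ can be simulated by parity programs too~\cite{KW93}. Each simulation has a polynomial overhead, and it is natural to ask whether that overhead is needed. Separations have long been known for read-once programs and for oblivious programs of linear length~\cite{KMW91,Kra92}. We are not aware of any for programs without such restrictions. \Nec's method gives the same bound in all these models, at best $\Omega(n^{3/2}/\log n)$~\cite{Pud87,KW93,BGMS16}.

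In this paper, we prove polynomial lower bounds for both problems, using a single structural property of programs with few contacts.

\subsection{Results}

\noindent\textbf{Determinant lower bounds.}
Our main result is a lower bound for the determinant that exceeds the number of variables by a polynomial factor.

\begin{theorem}[Determinant Lower Bound]\label{thm:det-intro}
Over every field, a branching program whose value is $\det(X)$ for all $X\in\bool^{N\times N}$ has size $\Omega(N^{5/2})$.
\end{theorem}

The theorem applies to algebraic branching programs and skew circuits that compute the determinant as a polynomial. It also applies to parity branching programs that decide whether a matrix over $\F_2$ is invertible. No homogeneity, layering or multilinearity is assumed.

\head{Separations.}
Next we show that none of the three simulations above can be made linear. A \emph{co-nondeterministic} program for $f$ is a nondeterministic program for $\neg f$. All branching programs in this paper are acyclic, as in~\cite{Juk12}.

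\begin{theorem}[Separations]\label{thm:sep-intro}
For $n=3N^2$, there are polynomial-time computable functions $\PATH$, $\PAR$ and $\MV$ of $n$ bits with the following properties.
\begin{enumerate}
\item $\PATH$ has a nondeterministic program with $O(n)$ edges. Its co-nondeterministic and parity programs have size $\Omega(n^{5/4})$.
\item $\PAR$ has a parity program with $O(n)$ edges. Its nondeterministic and co-nondeterministic programs have size $\Omega(n^{5/4})$.
\item $\MV$ has a span program over $\F_2$ of size $2n$. Its parity and nondeterministic programs have size $\Omega(n^{5/4})$.
\end{enumerate}
\end{theorem}

Together with $\neg\PATH$, the first two items separate all six ordered pairs of modes. They also give $\Omega(m^{5/2})$ lower bounds for directed connectivity on $m$ vertices (Corollary~\ref{cor:natural}). For non-explicit functions, the exponent in the first item rises from $5/4$ to $3/2$ (Appendix~\ref{app:gap}).

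\head{Parity branching programs.}
The best lower bound for general parity branching programs has been $\Omega(n^{3/2}/\log n)$ since the work of Karchmer and Wigderson~\cite{KW93}; see Volk~\cite{Vol26} for a recent account. Beame, Grosshans, McKenzie and Segoufin~\cite{BGMS16} proved that \Nec's method cannot give more. Our argument does.

\begin{theorem}[Parity Branching Programs]\label{thm:parity-intro}
There is a polynomial-time computable family of functions whose parity branching program size is $\Theta(n^{3/2}/\sqrt{\log n})$, where $n$ is the number of input bits.
\end{theorem}

The lower bound also holds for Element Distinctness (Corollary~\ref{cor:ed}).

\subsection{Techniques}

Our starting point is the work of Cavalar and Lu~\cite{CL21} on comparator circuits. A restriction may remove few gates from such a circuit, so they shrink the number of \emph{wires} instead. They choose a block of variables by averaging and fix everything outside it. A structural theorem of G\'al and Robere~\cite{GR20} then bounds the restricted circuit in terms of its wires alone. We follow this plan with contacts in the role of wires, and the new part is the structural theorem.

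\head{Shrinking the contacts.}
Suppose that a block $B$ of variables labels $\ell$ contacts. After the other variables are fixed, the rest of the program collapses to about $\ell^2/2$ coefficients $m_{ij}$, where $m_{ij}$ is the total weight of the paths from the $i$-th contact to the $j$-th. This quadratic normal form underlies the bounds of~\cite{Pud87,KW93}, and it is too weak for the determinant. If $B$ is a diagonal of the matrix, there are fewer than $N^2$ bits outside $B$. Counting subfunctions then gives at best $\ell=\Omega(N)$, which is the number of variables in $B$.

\head{A sharper structural lemma.}
The coefficients are not equally useful. List the contacts in topological order and call $j-i$ the \emph{length} of $m_{ij}$. The lengths along any path add up to $\ell+1$. So a path uses few long coefficients, while there are few short coefficients in the whole program. As a result, $D$ paths together can form only $2^{O(\ell\sqrt D)}$ monomials in the $m_{ij}$.

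Paths may cancel, so we cannot simply discard the coefficients that are rarely used. We use linear algebra instead. Evaluate the program at $D$ assignments to $B$, multiply the results, and view the product as a function of the variables outside $B$. All such products lie in one space of dimension $2^{O(\ell\sqrt D)}$. For fixed $D$, the exponent is linear in $\ell$ rather than quadratic.

Several ingredients here have earlier sources. The dimension of a space of products was used as a complexity measure by Shoup and Smolensky~\cite{SS97} and by Raz~\cite{Raz10}. Classifying edges by their span in a topological order goes back to Valiant~\cite{Val77}. A bound of the shape $\ell\sqrt D$ for unions of $D$ paths appears in the distance preservers of Coppersmith and Elkin~\cite{CE06}. For De Morgan formulas, Tal~\cite{Tal17} improved on the counting step of Andreev's argument~\cite{And87} by a different method.

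\head{The determinant.}
We split the matrix into $N$ diagonals, as in~\cite{Klo66,Kal85}. The evaluations on one diagonal span all principal minors of the remaining entries. By looking at leading monomials, we find $2^{\Omega(N^2)}$ linearly independent products of fewer than $N$ minors each. Hence $\ell\sqrt N=\Omega(N^2)$ for every diagonal, and the total size is $\Omega(N^{5/2})$.

\head{Separations and parity programs.}
Our Boolean functions consist of a table and many blocks, each of which can query the table. The products above then form a communication matrix for Disjointness, Inner Product or Equality on inputs as long as the table. The rank of such a matrix, unlike the number of subfunctions, depends on the mode of acceptance.

\subsection{Directions and open problems}

\noindent\textbf{Larger bounds for the determinant.}
A gap remains between $N^{5/2}$ and the $O(N^4)$ construction of~\cite{MV97}. Can the lower bound be raised to $N^3$? If edges may carry arbitrary affine forms, our theorem bounds the total number of occurrences of variables. Good bounds on the number of vertices in that model would need another idea.

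\head{Cycles and span programs.}
Our structural lemma needs a topological order, so we prove nothing about nondeterministic networks with cycles. Theorem~\ref{thm:sep-intro} shows that our criterion fails for span programs. Is there a useful substitute for either model?

\head{Average-case bounds and algorithms.}
Cavalar and Lu derive average-case lower bounds and $\#$SAT algorithms from their structural lemma. Our results are for the worst case only. Does Theorem~\ref{thm:parity-intro} have an average-case version?

\section{Preliminaries}

\subsection{Definitions and notations}

We write $[n]=\{1,\dots,n\}$, and $\log$ is to base 2. If $U$ is a linear space of functions from a set $R$ to $\F$, then $U^D$ is the span of all pointwise products of $D$ elements of $U$. Restricting the functions to a subset of $R$ cannot increase $\dim U^D$.

\head{Restrictions.}
A \emph{block} is a set $B$ of variables. We write an input as $(\rho,z)$, where $z\in\bool^B$ and the \emph{restriction} $\rho$ assigns Boolean values to all variables outside $B$.

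\head{Branching programs.}
Parallel edges are allowed. No edge enters the source and no edge leaves the target. We write $P(x)$ for the value of the program $P$ on the input $x$. For constants $\alpha$ and $\beta$, the function $\alpha P+\beta$ has a program of the same size: add a new source, with an edge labelled $\alpha$ to the old source and an edge labelled $\beta$ to the target.

Let $f$ be a Boolean function. A program $P$ \emph{recognises} $f$ if $P(x)\neq0$ exactly when $f(x)=1$. A parity program for $f$ is a program over $\F_2$ that recognises $f$. A nondeterministic program for $f$ is a program over $\mathbb R$ that recognises $f$ and whose constant labels are all 1. A real program \emph{sign-represents} $f$ if $P(x)<0$ when $f(x)=1$, and $P(x)>0$ when $f(x)=0$.

Some authors label the vertices by variables and count those vertices~\cite{BGMS16}. Each such vertex can be replaced by two contacts, so our lower bounds hold for acyclic programs of that kind up to a factor of 2. In a \emph{skew circuit}, every product gate has an input gate as one of its two arguments. A skew circuit with $s$ gates, inputs included, becomes a program of size at most $s$ by using one vertex for each gate.

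\head{Span programs.}
A span program~\cite{KW93} consists of a target vector and a list of vectors, each labelled by a literal. It accepts if the target is in the span of the vectors whose literals are true. Its size is the length of the list.

\subsection{Structural properties of branching programs}

Suppose that we have functions $m_{ij}\colon R\to\F$ for $0\le i<j\le\ell+1$. For a set $I=\{i_1<\dots<i_r\}\subseteq[\ell]$, define
\[
m_I=m_{0,i_1}\,m_{i_1,i_2}\cdots m_{i_r,\ell+1},
\]
with $m_\emptyset=m_{0,\ell+1}$. The following normal form is standard (compare~\cite{Pud87,KW93}). We need its literals and their order to be the same for all restrictions.

\begin{lemma}[Normal Form]\label{lem:normal}
Let $P$ be a program in which exactly $\ell$ contacts are labelled by literals of the block $B$. There are literals $\lambda_1,\dots,\lambda_\ell$ of $B$, and functions $m_{ij}$ of the restriction $\rho$, such that for all $\rho$ and $z$,
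\[
P(\rho,z)=\sum_{I\subseteq[\ell]} m_I(\rho)\prod_{i\in I}\lambda_i(z).
\]
\end{lemma}

\begin{proof}
Fix a topological order of the vertices. List the contacts of $B$ as $e_1,\dots,e_\ell$ in the order of their tails, breaking ties arbitrarily, and let $\lambda_i$ be the label of $e_i$. Every path meets these contacts in increasing order of index.

Let $m_{ij}(\rho)$ be the total weight under $\rho$ of the paths from the head of $e_i$ to the tail of $e_j$ that use no contact of $B$. For $i=0$ the paths start at the source, and for $j=\ell+1$ they end at the target. A path with no edges has weight 1.

Consider the source--target paths whose contacts of $B$ are exactly the $e_i$ with $i\in I$. Cutting such a path at these contacts gives one path counted by each factor of $m_I$. Conversely, any choice of such pieces joins up into a walk, and a walk in an acyclic graph is a path. So these paths contribute $m_I(\rho)\prod_{i\in I}\lambda_i(z)$, and we sum over $I$.
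\end{proof}

The next lemma is the structural result behind all our lower bounds. The estimate in its proof is the classical one for the number of integer partitions (see~\cite{LW01}).

\begin{lemma}[Few Products]\label{lem:products}
Let $m_{ij}\colon R\to\F$, for $0\le i<j\le\ell+1$, be arbitrary functions. Let $U$ be spanned by the constant function 1 and the functions $m_I$ for $I\subseteq[\ell]$. Then for every integer $D\ge1$,
\[
\dim U^D\le 2^{4(\ell+1)\sqrt D}.
\]
\end{lemma}

\begin{proof}
Put $L=\ell+1$. Define the \emph{length} of a monomial $\prod m_{ij}^{\mu_{ij}}$ to be $|\mu|=\sum\mu_{ij}(j-i)$. Every $m_I$ has length $L$, because the sum telescopes, and the constant 1 has length 0. Hence $U^D$ is contained in the span of the monomials of length at most $DL$.

Let $M$ be the number of exponent vectors $\mu$ with $|\mu|\le DL$. For every $\theta>0$,
\[
M\le\sum_{\mu}e^{\theta(DL-|\mu|)}=e^{\theta DL}\prod_{i<j}\frac1{1-e^{-\theta(j-i)}},
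\]
where the sum is over all vectors of non-negative integers. For each $d\ge1$, at most $L$ pairs satisfy $j-i=d$. Moreover,
\[
\sum_{d\ge1}\ln\frac1{1-e^{-\theta d}}
=\sum_{d\ge1}\sum_{r\ge1}\frac{e^{-\theta dr}}{r}
=\sum_{r\ge1}\frac1{r(e^{\theta r}-1)}
\le\sum_{r\ge1}\frac1{\theta r^2}=\frac{\pi^2}{6\theta}.
\]
Therefore $\ln M\le L\left(\theta D+\pi^2/(6\theta)\right)$. Taking $\theta=\pi/\sqrt{6D}$ gives $\ln M\le\pi\sqrt{2/3}\cdot L\sqrt D$. The lemma follows, since $\pi\sqrt{2/3}<2.57<4\ln2$.
\end{proof}

\section{Lower Bounds from a Product Property}\label{sec:criterion}

We now combine shrinkage with the two lemmas to get a general criterion.

\begin{definition}[Evaluation Space]
Let $f\colon\bool^n\to\F$ and let $B$ be a block. The space $V_B(f)$ is spanned by the constant function 1 and the functions $\rho\mapsto f(\rho,z)$, for $z\in\bool^B$.
\end{definition}

\begin{theorem}\label{thm:criterion}
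Let $P$ be a branching program over any field, let $B_1,\dots,B_m$ be disjoint blocks, and let $D\ge1$ be an integer. If $\dim V_{B_i}(P)^D\ge K$ for every $i\in[m]$, then $P$ has size at least
\[
m\left(\frac{\log K}{4\sqrt D}-1\right).
\]
\end{theorem}

\begin{proof}
Let $s$ be the size of $P$. By averaging, some block $B_i$ labels only $\ell\le s/m$ contacts. Apply Lemma~\ref{lem:normal} to this block. For each $z$, the function $\rho\mapsto P(\rho,z)$ is a linear combination of the functions $m_I$. So $V_{B_i}(P)$ is contained in the space $U$ of Lemma~\ref{lem:products}, and $\log K\le4(s/m+1)\sqrt D$.
\end{proof}

When $P$ merely recognises a function, we know only where its value vanishes. That is enough if the zeros form a triangular pattern, as in the argument of R\'onyai, Babai and Ganapathy~\cite{RBG01}.

\begin{lemma}\label{lem:triangular}
Let $P$ recognise $f$, let $B$ be a block, and let $(\mathcal T,\preceq)$ be a finite partially ordered set. Suppose that each $T\in\mathcal T$ has a restriction $\rho_T$ and \emph{tests} $z_{T,1},\dots,z_{T,D}\in\bool^B$ such that, for all $T,T'\in\mathcal T$,
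\[
f(\rho_{T'},z_{T,j})=1\text{ for every }j\in[D]\quad\Longleftrightarrow\quad T'\preceq T.
\]
Then $\dim V_B(P)^D\ge|\mathcal T|$.
\end{lemma}

\begin{proof}
The function $Q_T(\rho)=\prod_{j}P(\rho,z_{T,j})$ lies in $V_B(P)^D$, and $Q_T(\rho_{T'})\neq0$ exactly when $T'\preceq T$. Order $\mathcal T$ by a linear extension of $\preceq$. The matrix $(Q_T(\rho_{T'}))_{T,T'}$ is then triangular with non-zero diagonal, so the $Q_T$ are linearly independent.
\end{proof}

\section{Determinant Lower Bounds}

This section proves Theorem~\ref{thm:det-intro}. We begin with a large independent family of products of minors.

\subsection{Products of minors}

Let $X=(x_{ij})$ and $Y=(y_{ij})$ be $k\times k$ matrices of distinct variables. For $I,J\subseteq[k]$ with $|I|=|J|$, write $X_{I,J}$ for the submatrix with rows $I$ and columns $J$, and put
\[
\Delta_{I,J}=\det(X_{I,J})\cdot\det(Y_{I,J}),\qquad\Delta_{\emptyset,\emptyset}=1.
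\]
We use a monomial order in which the leading term of a minor is its diagonal, a standard tool for determinantal rings~\cite{Stu90}.

\begin{lemma}\label{lem:minors}
Over every field, there are $2^{k^2}$ products of $2k-1$ polynomials $\Delta_{I,J}$ each that are linearly independent as functions on $\bool^{2k^2}$.
\end{lemma}

\begin{proof}
Order the monomials lexicographically, with
\[
x_{11}>x_{12}>\dots>x_{1k}>x_{21}>\dots>x_{kk}>y_{11}>y_{12}>\dots>y_{kk}.
\]
If $I=\{i_1<\dots<i_r\}$ and $J=\{j_1<\dots<j_r\}$, the leading term of $\det(X_{I,J})$ is $x_{i_1j_1}\cdots x_{i_rj_r}$. Indeed, the largest monomial matches the first row with the first column, then the second row with the second column, and so on. The same holds for $Y$.

Fix a set $T\subseteq[k]\times[k]$. For each of the $2k-1$ integers $\delta$ with $|\delta|<k$, let
\[
I_\delta=\{i:(i,i+\delta)\in T\},\qquad J_\delta=\{i+\delta:i\in I_\delta\}.
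\]
The diagonal of the submatrix with rows $I_\delta$ and columns $J_\delta$ consists exactly of the positions $(i,j)\in T$ with $j-i=\delta$. Leading terms multiply, so the leading term of
\[
Q_T=\prod_{|\delta|<k}\Delta_{I_\delta,J_\delta}
\qquad\text{is}\qquad
w_T=\prod_{(i,j)\in T}x_{ij}\,y_{ij}.
\]
Note that $w_T$ is multilinear.

Let $\widetilde Q_T$ be obtained from $Q_T$ by replacing every positive exponent with 1. This multilinear polynomial agrees with $Q_T$ on the Boolean cube. The replacement leaves $w_T$ unchanged. It sends every other monomial of $Q_T$ to one of its divisors, which is still smaller than $w_T$. Hence $\widetilde Q_T$ also has leading term $w_T$.

The monomials $w_T$ are distinct, so the $2^{k^2}$ polynomials $\widetilde Q_T$ are linearly independent. A non-zero multilinear polynomial does not vanish on the whole cube, so they are also independent as functions.
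\end{proof}

\subsection{Proof of the determinant lower bound}

The following is Theorem~\ref{thm:det-intro} with explicit constants.

\begin{theorem}\label{thm:det}
Let $N\ge2$ and $k=\lfloor N/2\rfloor$. Over every field, a program whose value equals the determinant on all of $\bool^{N\times N}$ has size at least $N\left(k^{3/2}/6-1\right)$.
\end{theorem}

\begin{proof}
For $t=0,\dots,N-1$, let $B_t$ be the block of entries in the positions $(i,j)$ with $j-i\equiv t\pmod N$. These $N$ blocks are disjoint. We claim that, for every $t$,
\begin{equation}\label{eq:det}
\dim V_{B_t}(\det)^{2k-1}\ge2^{k^2}.
\end{equation}
A cyclic shift of the columns moves $B_t$ to the main diagonal and multiplies the determinant by $\pm1$. It is therefore enough to treat $t=0$.

A restriction is now a $0/1$ matrix $A$ with zero diagonal, and
\[
\det(A+\mathrm{diag}(z))=\sum_{S\subseteq[N]}\det(A_{S,S})\prod_{i\notin S}z_i.
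\]
By M\"obius inversion, each coefficient of a multilinear polynomial in $z$ is a fixed signed sum of its values on $\bool^N$. So every principal minor $A\mapsto\det(A_{S,S})$ belongs to $V_{B_0}(\det)$.

Consider only the matrices
\[
A=\begin{pmatrix}0&X\\Y^{\top}&0\end{pmatrix},\qquad X,Y\in\bool^{k\times k},
\]
padded with a zero row and column if $N$ is odd. For $|I|=|J|$ and $S=I\cup\{k+j:j\in J\}$, we have
\[
\det(A_{S,S})=(-1)^{|I|}\det(X_{I,J})\det(Y_{I,J})=(-1)^{|I|}\Delta_{I,J}.
\]
Thus, on these matrices, $V_{B_0}(\det)^{2k-1}$ contains all the products of Lemma~\ref{lem:minors}. This proves~\eqref{eq:det}.

Theorem~\ref{thm:criterion} with $m=N$, $D=2k-1$ and $K=2^{k^2}$ now shows that the size is at least
\[
N\left(\frac{k^2}{4\sqrt{2k-1}}-1\right)\ge N\left(\frac{k^{3/2}}{6}-1\right).\qedhere
\]
\end{proof}

\section{Separations}

\subsection{The hard functions}\label{sec:hard}

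The input consists of three matrices $X,Y,Z\in\bool^{N\times N}$, so $n=3N^2$. We write $X_i$ for the $i$-th row of $X$, and likewise for $Y$ and $Z$. The $a$-th unit row vector is $e_a$, and $\mathbf 1$ is the all-ones row vector.

\begin{definition}
Let $u=\sum_iX_i$ and $v=\sum_jZ_j$, and consider the integer
\[
W=uYv^{\top}=\sum_{i,a,b,j}X_{ia}Y_{ab}Z_{jb}.
\]
We set $\PATH=1$ if $W>0$, $\PAR=1$ if $W$ is odd, and $\MV=1$ if $uY\equiv v\pmod 2$. Otherwise the respective function is 0.
\end{definition}

Let $G$ be the program with a source, a target, and four layers of $N$ vertices, indexed in order by $i,a,b,j$. Edges labelled 1 join the source to the first layer and the last layer to the target. The edges $i\to a$, $a\to b$ and $b\to j$ are labelled $X_{ia}$, $Y_{ab}$ and $Z_{jb}$. Then $G$ has $n+2N$ edges and value $W$. It is a nondeterministic program for $\PATH$ and, read modulo 2, a parity program for $\PAR$.

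\begin{proposition}\label{prop:span}
$\MV$ has a span program over $\F_2$ of size $2n$.
\end{proposition}

\begin{proof}
For each input variable $\xi$, introduce two unknowns $\alpha(\xi)$ and $\beta(\xi)$ over $\F_2$. Consider the linear system
\begin{align*}
\alpha(X_{ia})+\beta(X_{ia})&=1, &
\alpha(Y_{ab})+\beta(Y_{ab})+\textstyle\sum_i\alpha(X_{ia})&=0,\\
\alpha(Z_{jb})+\beta(Z_{jb})&=1, &
\textstyle\sum_a\alpha(Y_{ab})+\sum_j\alpha(Z_{jb})&=0,
\end{align*}
with one equation for each choice of the free indices. The span program has the coefficient vector of $\alpha(\xi)$, labelled $\xi$, and the coefficient vector of $\beta(\xi)$, labelled $\neg\xi$. Its target is the right-hand side. It accepts exactly when the system has a solution with $\alpha(\xi)=0$ whenever $\xi=0$, and $\beta(\xi)=0$ whenever $\xi=1$.

Under these conditions, the first three families of equations have a unique solution. In it, $\alpha(X_{ia})=X_{ia}$, $\alpha(Z_{jb})=Z_{jb}$ and $\alpha(Y_{ab})=u_aY_{ab}$. The last family then says that $uY\equiv v\pmod 2$.
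\end{proof}

\subsection{Proof of the separations}

For $\PAR$ we need the following result.

\begin{theorem}[Forster~\cite{For02}]\label{thm:forster}
Let $M$ be a real matrix with rows and columns indexed by $\bool^q$. If $(-1)^{\langle x,y\rangle}M_{xy}>0$ for all $x$ and $y$, then $M$ has rank at least $2^{q/2}$.
\end{theorem}

We prove the lower bounds for more general programs than Theorem~\ref{thm:sep-intro} requires.

\begin{theorem}\label{thm:sep}
Over every field, a program that recognises $\neg\PATH$ or $\MV$ has size at least $N(N^{3/2}/4-1)$. A real program that sign-represents $\PAR$ has size at least $N(N^{3/2}/8-1)$.
\end{theorem}

\begin{proof}
For $i\in[N]$, let $B_i$ consist of the $2N$ variables in the rows $X_i$ and $Z_i$. Fix $i$. For a table $T\in\bool^{N\times N}$, let $\rho_T$ set $Y=T$ and set all other rows of $X$ and $Z$ to zero. Under $\rho_T$, the assignment to $B_i$ is the pair $(u,v)$ itself. Let $P$ be the given program. In each case we bound $\dim V_{B_i}(P)^N$ from below.

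\head{The function $\neg\PATH$.}
The tests for $T$ are $(e_a,\mathbf 1-T_a)$ for $a\in[N]$. Under $\rho_{T'}$, the $a$-th test has $W=\sum_bT'_{ab}(1-T_{ab})$. So all $N$ tests are accepted exactly when $T'\le T$ entrywise. By Lemma~\ref{lem:triangular}, the dimension is at least $2^{N^2}$.

\head{The function $\MV$.}
The tests for $T$ are $(e_a,T_a)$ for $a\in[N]$. Under $\rho_{T'}$, the $a$-th test is accepted exactly when $T'_a=T_a$. Lemma~\ref{lem:triangular}, with equality as the partial order, again gives dimension at least $2^{N^2}$.

\head{The function $\PAR$.}
The function $Q_T(\rho)=\prod_aP(\rho,(e_a,T_a))$ lies in $V_{B_i}(P)^N$. The sign of $Q_T(\rho_{T'})$ is
\[
\prod_a(-1)^{\langle T'_a,T_a\rangle}=(-1)^{\sum_{a,b}T'_{ab}T_{ab}}.
\]
By Theorem~\ref{thm:forster} with $q=N^2$, the functions $Q_T$ span a space of dimension at least $2^{N^2/2}$.

\vspace{0.2cm}
All three bounds now follow from Theorem~\ref{thm:criterion} with $m=D=N$.
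\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep-intro}]
The upper bounds were shown in Section~\ref{sec:hard}. For the lower bounds, note that $N^{5/2}=(n/3)^{5/4}$.

A co-nondeterministic program for $\PATH$ recognises $\neg\PATH$. So does $1+P$, if $P$ is a parity program for $\PATH$. Parity and nondeterministic programs for $\MV$ recognise $\MV$.

The value of a nondeterministic program is a non-negative integer. Hence, if $P$ is a nondeterministic program for $\PAR$, then $\frac12-P$ sign-represents $\PAR$. If $P$ is a co-nondeterministic one, then $P-\frac12$ does. Theorem~\ref{thm:sep} applies in every case.
\end{proof}

\begin{corollary}\label{cor:natural}
Directed $s$--$t$ connectivity on $m$ vertices needs co-nondeterministic and parity programs of size $\Omega(m^{5/2})$. Invertibility of $m\times m$ matrices over $\F_2$ needs nondeterministic and co-nondeterministic programs of size $\Omega(m^{5/2})$.
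\end{corollary}

\begin{proof}
Fixing variables does not increase size. The function $\PATH$ is $s$--$t$ connectivity on the $4N+2$ vertices of $G$, with all but $n$ of the possible edges fixed. This gives the first claim.

Let $A$ be the matrix of edge labels of $G$. Since $G$ is acyclic, over $\F_2$ we have $\det(I+A)=1$ and $(I+A)^{-1}=\sum_{r\ge0}A^r$. By Cramer's rule, $\PAR$ is the determinant of $I+A$ with the row of the target and the column of the source removed. This matrix has order $4N+1$, and each entry is a constant or a distinct variable. This gives the second claim.

For other values of $m$, pad with isolated vertices or with an identity block.
\end{proof}

\section{Parity Branching Programs}

We use a variant of Andreev's function~\cite{And87} in which the entries of the table are words rather than bits.

\begin{definition}[Word Lookup]
Let $r\ge1$. The input of $\LOOK_r$ consists of a table $T\colon\bool^r\times\bool^r\to\bool^r$ and strings $y^1,\dots,y^{4^r}\in\bool^{3r}$. Write $y^1\oplus\dots\oplus y^{4^r}=(a,b,c)$ with $a,b,c\in\bool^r$. The output is 1 exactly when $T(a,b)=c$.
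\end{definition}

The number of input bits is $n=4r\cdot4^r$, so $r\cdot8^r=\Theta(n^{3/2}/\sqrt{\log n})$. The next statement therefore implies Theorem~\ref{thm:parity-intro}.

\begin{theorem}
The smallest parity program for $\LOOK_r$ has size between $4^r\left(r2^r/4-1\right)$ and $5r\cdot8^r$.
\end{theorem}

\begin{proof}
For the lower bound, the blocks are the $4^r$ strings $y^i$. Fix one of them. Let $\rho_T$ set the table to $T$ and the other strings to zero. The tests for $T$ are the $4^r$ triples $(a,b,T(a,b))$, and they are all accepted under $\rho_{T'}$ exactly when $T'=T$. Lemma~\ref{lem:triangular} and Theorem~\ref{thm:criterion}, with $m=D=4^r$ and $\log K=r4^r$, give the bound.

For the upper bound, first treat the bits of $a,b,c$ as variables. We join $r$ stages in series, where stage $i$ has value $1+c_i+T(a,b)_i$ over $\F_2$. The product of these values is $\LOOK_r$.

Stage $i$ starts with a binary tree, directed away from its root, that reads $a$. The path to its leaf $\alpha$ has weight 1 if $a=\alpha$ and weight 0 otherwise. The stage ends with a similar tree for $b$, directed towards its root. Leaf $\alpha$ of the first tree is joined to leaf $\beta$ of the second by a contact labelled $T(\alpha,\beta)_i$. This part has value $T(a,b)_i$. Two more edges, labelled $1$ and $c_i$, join the first root to the second.

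In total there are $r4^r$ contacts for the table and at most $4r\cdot2^r$ contacts for $a,b,c$. Each bit of $a,b,c$ is a sum of $4^r$ input variables. So each of the latter contacts can be replaced by $4^r$ parallel contacts, together with a constant edge if the literal is negated. The resulting size is at most $4r\cdot8^r+r4^r\le5r\cdot8^r$.
\end{proof}

Element Distinctness takes $m=2^r$ strings of $2r$ bits and asks whether they are pairwise different. Here $n=2r\cdot2^r$.

\begin{corollary}\label{cor:ed}
Parity programs for Element Distinctness have size $\Omega(n^{3/2}/\sqrt{\log n})$.
\end{corollary}

\begin{proof}
If $P$ is such a program, then $1+P$ recognises the inputs with a repeated string. The blocks are the $m$ strings; fix one of them. For a set $S\subseteq\bool^{2r}$ of size $m-1$, let $\rho_S$ assign the elements of $S$ to the other strings. The tests for $S$ are its elements, and they are all accepted under $\rho_{S'}$ exactly when $S'=S$.

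There are $\binom{m^2}{m-1}\ge m^{m-1}$ such sets. By Lemma~\ref{lem:triangular} and Theorem~\ref{thm:criterion} with $D=m-1$, the size is at least $m\left(r\sqrt{m-1}/4-1\right)=\Omega(n^{3/2}/\sqrt{\log n})$.
\end{proof}

\appendix

\section{A Larger Gap for Non-explicit Functions}\label{app:gap}

For a fixed table $T\in\bool^{N\times N}$ and $u,v\in\bool^N$, let $g_T(u,v)=1$ exactly when $uTv^{\top}>0$. This function has a nondeterministic program of size $2N$. It uses contacts $u_a$ out of the source, contacts $v_b$ into the target, and a constant edge $a\to b$ whenever $T_{ab}=1$.

\begin{proposition}
Fix a field $\F$. For all but a $2^{-\Omega(N^2)}$ fraction of the tables $T$, every program over $\F$ that recognises $\neg g_T$ has size at least $\lfloor N^{3/2}/8\rfloor$. In particular, for most $T$, co-nondeterministic and parity programs for $g_T$ have size $\Omega(N^{3/2})$.
\end{proposition}

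\begin{proof}
Let $\ell=\lfloor N^{3/2}/8\rfloor-1$. Call $T$ \emph{easy} if $\neg g_T$ is recognised by a program $P_T$ of size at most $\ell$. By adding isolated contacts, we may assume that the size is exactly $\ell$. Apply Lemma~\ref{lem:normal} with all $2N$ variables in the block. This describes $P_T$ by a sequence of $\ell$ literals and by field elements $m_{ij}(T)$.

Fix a sequence of literals, and let $R$ be the set of easy tables that have this sequence. View the $m_{ij}$ as functions on $R$. For each $(u,v)$, the function $T'\mapsto P_{T'}(u,v)$ lies in the space $U$ of Lemma~\ref{lem:products}. So for each $T\in R$, the function
\[
Q_T(T')=\prod_{a\in[N]}P_{T'}(e_a,\mathbf 1-T_a)
\]
lies in $U^N$. It is non-zero exactly when $T'\le T$ entrywise, so these functions are linearly independent. Hence $|R|\le2^{4(\ell+1)\sqrt N}\le2^{N^2/2}$.

There are $(4N)^\ell=2^{o(N^2)}$ sequences of literals, so at most $2^{N^2/2+o(N^2)}$ of the $2^{N^2}$ tables are easy. For the last claim, take $\F=\mathbb R$ and $\F=\F_2$.
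\end{proof}

\end{document}
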